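\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\W}{\mathbb W}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\SB}{\mathcal S}
\newcommand{\x}{\mathbf x}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\sd}{\bigtriangleup}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\medskip\textit{#1}.}
\DeclareMathOperator{\dist}{dist}

\begin{document}

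\title[Mumford--Shah minimizers in the Heisenberg group]{Partial regularity of Mumford--Shah minimizers in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two regularity results for minimizers of the Mumford--Shah functional in the Heisenberg group $\He^n$, $n\ge2$. Outside a closed set of dimension less than $2n+1$, the discontinuity set is an $H$-regular hypersurface with H\"older continuous normal. If the datum is smooth, this hypersurface is of class $C^\infty$. This extends to $\He^n$ the Euclidean theorems of Ambrosio, Fusco and Pallara, of David, and of Rigot.
\end{abstract}

\maketitle

\section{Introduction}

The calculus of functions with jumps in the Heisenberg group $\He^n$ rests on the structure theorem for sets of finite perimeter proved in~\cite{FSSC}. The fine properties, the approximation and the compactness of special functions of bounded variation are now understood, see~\cite{SY,DV,DDV,DM}. The model variational problem for these functions is the minimization of the Mumford--Shah functional
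\begin{equation}\label{eq:MS}
\int_\Omega|\nabla u|^2+\sigma(S_u)+L\int_\Omega|u-g|^2,\qquad \Omega\subset\He^n\text{ open},\quad L\ge0,
\end{equation}
a version of which occurs in models of vision,~\cite{CMS}. Here $\nabla u$ is the horizontal gradient, $S_u$ is the discontinuity set of $u$, and $\sigma$ is the $(2n+1)$-dimensional spherical measure. The regularity of $S_u$ for minimizers has remained an open problem. To our knowledge, the only available information is its intrinsic rectifiability, which holds for every function of bounded variation and is compatible with fractal behaviour in the Euclidean sense,~\cite{KS}.

In Euclidean space, $S_u$ is essentially closed by the theorem of De Giorgi, Carriero and Leaci,~\cite{DCL}. It is a $C^{1,\alpha}$ hypersurface outside a closed negligible set by the theorems of David~\cite{D} and of Ambrosio, Fusco and Pallara~\cite{AFP1}. The exceptional set has lower dimension,~\cite{D,R,MaS}, and the regular part is smooth for smooth data,~\cite{AFP2}. We refer to the monograph~\cite{AFP} and, for recent work in the plane, to~\cite{Dea}.

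The proof in~\cite{AFP1} uses inner variations and deformations that squeeze $S_u$ onto a graph. These tools are missing in $\He^n$, where a diffeomorphism that is not contact may make the energy infinite. The difficulty is already present for perimeter minimizers. For these, one knows Lipschitz approximations~\cite{M14,MS}, a height estimate~\cite{MV} and partial results on the blow-up~\cite{M15}, but we know of no excess decay theorem in the literature.

Our first result is the partial regularity theorem in $\He^n$. An \emph{$H$-regular hypersurface} is locally the zero set of a continuous function with continuous non-vanishing horizontal gradient. Dimensions and H\"older conditions refer to the Carnot--Carath\'eodory distance. Local minimizers are taken in the class $\SB(\Omega)$ of locally bounded special functions of bounded variation, with respect to compactly supported perturbations. Precise definitions are in Section~\ref{sec:prel}.

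\begin{theorem}\label{th:A}
Let $n\ge2$. There is $\delta(n)>0$ for which the following holds. Let $u$ be a local minimizer of~\eqref{eq:MS} with $g\in L^\infty_{loc}(\Omega)$, and let $K=\overline{S_u}\cap\Omega$. Then $\sigma(K\setminus S_u)=0$ and there is a relatively closed set $\Sigma\subset K$, with
\[
\dim\Sigma\le 2n+1-\delta(n),
\]
such that $K\setminus\Sigma$ is an $H$-regular hypersurface whose horizontal normal is locally $\alpha$-H\"older continuous for every $\alpha<\frac12$.
\end{theorem}

Theorem~\ref{th:A} is a case of Theorem~\ref{th:main}, which concerns almost minimizers. That class also contains the characteristic functions of perimeter minimizers, see Remark~\ref{rem:per}. Our second result gives regularity in the Euclidean sense.

\begin{theorem}\label{th:B}
In Theorem~\ref{th:A}, assume that $g\in C^\infty(\Omega)$. Then $K\setminus\Sigma$ is a $C^\infty$ hypersurface of $\R^{2n+1}$ without characteristic points, and $u$ is $C^\infty$ up to $K\setminus\Sigma$ from either side.
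\end{theorem}

The main step is a decay estimate for an excess that compares $S_u$ with an almost flat boundary $\de^*E$. We never deform $S_u$. Instead, we cut $E$ between two Euclidean Lipschitz graphs. Comparison by union and intersection is classical for minimal surfaces. Here the gap $b$ between the two graphs grows from zero to infinity across a thin annulus, with gradient controlled by powers of $b$ close to $1$. The cut is then cheap if the normalized height of $\de^*E$ converges in $L^p$ for some $p>2$. We obtain this convergence, up to a truncation, without using minimality.

Several ingredients come from earlier work. The isoperimetric inequality on vertical slices is used as in~\cite{MV}. We combine it with a Cauchy--Schwarz estimate which, for intrinsic Lipschitz graphs, is~\cite[Lemma~5.2]{MS}. The truncation of $u$ follows~\cite{DCL}, the holes of $S_u$ are filled by a level set as in~\cite{DS}, and the dimension bound comes from porosity as in~\cite{D,R,MaS}. Theorem~\ref{th:B} is proved by polynomial approximation in the manner of~\cite{Cam,Caf}.

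We use in an essential way that vertical hyperplanes are Carnot groups, which is false in $\He^1$. The case $n=1$ and the best value of $\delta(n)$ are left open.

\section{Preliminaries}\label{sec:prel}

This section collects the notation, the known results that we use, and two elementary lemmas. We always assume $n\ge2$. In arguments involving sequences, the constants $C$ and $c$ do not depend on the index $k$.

\subsection{The Heisenberg group}

We write points of $\He^n=\R^{2n}\times\R$ as $p=(z,t)$, where $z=(x_1,y_1,\dots,x_n,y_n)$. The product and the dilations are
\[
(z,t)*(z',t')=\Big(z+z',\,t+t'+2\sum_j(y_jx_j'-x_jy_j')\Big),\qquad\delta_r(z,t)=(rz,r^2t).
\]
The left invariant fields $X_j=\de_{x_j}+2y_j\de_t$ and $Y_j=\de_{y_j}-2x_j\de_t$ satisfy $[X_j,Y_j]=-4\de_t$. We let $\nabla=(X_1,Y_1,\dots,X_n,Y_n)$, $\Delta=\nabla\cdot\nabla$ and $Q=2n+2$. Lebesgue measure is denoted by $|\cdot|$, the Carnot--Carath\'eodory distance by $d$, and its open balls by $B_r(p)$, with $B_r=B_r(0)$. The ball $B_1$ has the form $\{|z|<1,\ |t|<t_0(|z|)\}$. In particular, its intersections with $\{x_1=s\}$ and with $\{\pm x_1>0\}$ are connected.

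For a unit vector $\nu\in\R^{2n}$, let $H_\nu=\{\langle z,\nu\rangle>0\}$. Unitary rotations of $z$ preserve the whole structure, so we can reduce to $H=H_{e_1}=\{x_1>0\}$. Let $\W=\de H$. We identify $w*se_1$ with $(s,w)\in\R\times\W$. These coordinates preserve volume. Denoting now by $t$ the last coordinate of $w$, we have $\nabla=(\de_s,\nabla_s)$, where
\[
\nabla_s=(\de_{y_1}-4s\de_t,X_2,Y_2,\dots,X_n,Y_n)=\nabla_0-4s\,e\,\de_t,\qquad e=(1,0,\dots,0)\in\R^{2n-1}.
\]
The subgroup $\W=\R\times\He^{n-1}$ is a Carnot group of homogeneous dimension $Q-1$, with horizontal gradient $\nabla_0$ and sub-Laplacian $\Delta_0$. Let $D_r$ be its ball of radius $r$ centered at $0$, and let $C_r=(-r,r)\times D_r$. Then $C_r\subset B_{2r}$. We fix $r_0=r_0(n)>0$ such that $\overline B_{4r_0}\subset C_{1/4}$.

\subsection{Sets of finite perimeter}

If $E$ has locally finite perimeter, we write its distributional horizontal gradient as $D\one_E=\nu_E\mu_E$, with $|\nu_E|=1$. We split $\nu_E=(\nu_E^1,\nu_E')\in\R\times\R^{2n-1}$. Let $\de^*E$ be the set of points where $E$ has neither density $0$ nor density $1$.

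By~\cite{FSSC,A}, see also~\cite{Mag}, we have $\mu_E=\sigma\res\de^*E$, where $\sigma$ is a fixed multiple of the $(Q-1)$-dimensional spherical measure of the box distance. This fixes the normalization in~\eqref{eq:MS}. Moreover, at $\sigma$-a.e.\ $p\in\de^*E$ the sets $\delta_{1/r}(p^{-1}*E)$ converge to $H_{\nu_E(p)}$ as $r\to0$. Convergence of sets is meant in $L^1_{loc}$. By the blow-up property and~\cite{AS},
\begin{equation}\label{eq:loc}
\nu_E=\pm\nu_F\quad\sigma\text{-a.e.\ on }\de^*E\cap\de^*F,\quad\text{with the sign $+$ if }E\subset F.
\end{equation}

In $\He^n$ and in $\W$ we use the Poincar\'e inequality, the compact embedding of $BV$ in $L^1_{loc}$, the coarea formula, and the global and relative isoperimetric inequalities, see~\cite{GN}. In $\He^n$ the last one reads $\min\{|E\cap B|,|B\setminus E|\}^{1-1/Q}\le C\mu_E(B)$ for every ball $B$.

For Borel sets $A$, Eilenberg's inequality~\cite[2.10.25]{Fe} gives
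\begin{equation}\label{eq:eil}
\int_0^\infty\sigma(A\cap\de B_\rho)\,d\rho\le C|A|.
\end{equation}
If $\sigma\res A$ is locally finite, its upper $(Q-1)$-density is positive $\sigma$-a.e.\ on $A$ and zero $\sigma$-a.e.\ outside $A$, see~\cite[2.10.19]{Fe}.

The \emph{excess measures} of $E$ are
\[
\x_{E,\nu}=\tfrac12|\nu_E-\nu|^2\mu_E,\qquad \x_E=\x_{E,e_1}=\mu_E-\de_s\one_E.
\]
Since $|\nu_E'|^2\le2(1-\nu_E^1)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big(\int_A|\nu_E'|\,d\mu_E\Big)^2\le2\,\x_E(A)\,\mu_E(A).
\end{equation}

A continuous function $h$ on an open subset of $\W$ is a \emph{graph function} if $E=\{s>h(w)\}$ has locally finite perimeter and $\nu^1_E$ is locally bounded below by a positive constant. Testing $D\one_E$ with functions of $w$ alone, we find that $\nabla^hh:=\nabla_0h-2\,\de_t(h^2)\,e$ is locally bounded and that, parametrizing the graph by $w$,
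\begin{equation}\label{eq:graph}
D\one_E=(1,-\nabla^hh)\,dw,\qquad\mu_E=\sqrt{1+|\nabla^hh|^2}\,dw,\qquad\x_E\le\tfrac12|\nabla^hh|^2\,dw.
\end{equation}
Euclidean Lipschitz functions are graph functions. So are the functions that describe $H$-regular hypersurfaces transversal to $X_1$, by the implicit function theorem of~\cite{FSSC}. In both cases $\de^*E$ is the whole graph. By~\eqref{eq:loc}, maxima and minima of graph functions are graph functions, and two graph functions have the same $\nabla^hh$ a.e.\ on the set where they agree.

\subsection{Functions with jumps}

Let $S_u$ be the set of points where $u$ has no approximate limit. We denote by $\SB(\Omega)$ the class of locally bounded functions $u$ such that $Du$ is a Radon measure with singular part concentrated on $S_u$, and
\[
\F(u;A):=\int_A|\nabla u|^2+\sigma(S_u\cap A)<\infty\qquad\text{for all }A\subset\subset\Omega.
\]
Here $\nabla u$ is the density of the absolutely continuous part of $Du$. By~\cite[Theorems~1.5 and~1.7]{DV}, at $\sigma$-a.e.\ point of $S_u$ the function $u$ has one-sided limits $u^\pm$ with respect to a direction $\nu_u$, and
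\begin{equation}\label{eq:jump}
Du=\nabla u\,dp+(u^+-u^-)\,\nu_u\,\sigma\res S_u.
\end{equation}

The class $\SB(\Omega)$ contains $\one_E$ whenever $E$ has locally finite perimeter, and $S_{\one_E}=\de^*E$. It is stable under sums, products, maxima and minima, with the usual rules for $\nabla$, see~\cite{DV,DDV,DM}. We let $T_\lambda u=\max\{-\lambda,\min\{u,\lambda\}\}$. By the coarea formula, for any open $A\subset\Omega$ and $a<b$ there is $\xi\in(a,b)$ such that $\{u>\xi\}$ has locally finite perimeter and
\begin{equation}\label{eq:coarea}
\sigma\big(A\cap\de^*\{u>\xi\}\setminus S_u\big)\le\frac1{b-a}\int_{A\cap\{a<u<b\}}|\nabla u|.
\end{equation}

\subsection{Almost minimizers and excess}

We fix $\beta\in(0,1]$. A function $u\in\SB(\Omega)$ is a \emph{$\Lambda$-minimizer} in $\Omega$ if
\[
\F(u;B_r(p))\le\F(v;B_r(p))+\Lambda r^{Q-1+\beta}
\]
whenever $v\in\SB(\Omega)$ and $\{u\ne v\}\subset\subset B_r(p)\subset\subset\Omega$. We write $K=K_u=\overline{S_u}\cap\Omega$.

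By truncating competitors, one sees that the minimizers in Theorem~\ref{th:A} are $\Lambda$-minimizers with $\beta=1$ in every $\Omega'\subset\subset\Omega$, for some $\Lambda$ depending on $\Omega'$. By~\eqref{eq:eil} and homogeneity, $\sigma(\de B_\rho)=C\rho^{Q-1}$. Hence, replacing $u$ with $0$ in a ball, we get
\begin{equation}\label{eq:upper}
\F(u;B_r(p))\le(C+\Lambda r^\beta)\,r^{Q-1}\qquad\text{if }B_r(p)\subset\Omega.
\end{equation}

\begin{definition}[Excess]
The \emph{excess} of $u$ in $B=B_r(p)$ is
\begin{equation}\label{eq:exc}
\e(u,p,r)=r^{1-Q}\inf_{E,\nu}\Big\{\int_B|\nabla u|^2+\sigma\big((S_u\sd\de^*E)\cap B\big)+\x_{E,\nu}(B)\Big\},
\end{equation}
where $E$ has finite perimeter in $B$ and $|\nu|=1$.
\end{definition}

\begin{remark}[Scaling]
If $u$ is a $\Lambda$-minimizer, then $u_{p,r}=r^{-1/2}u(p*\delta_r(\cdot))$ is a $\Lambda r^\beta$-minimizer, and $\e(u_{p,r},0,1)=\e(u,p,r)$. Results stated in $B_1$ will thus be used in any ball.
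\end{remark}

\begin{lemma}[Gluing]\label{lem:glue}
Let $u,v\in\SB(B_1)$ and $0<r<r'<1$. There is $\rho\in(r,r')$ such that the function $\tilde v$, equal to $v$ in $B_\rho$ and to $u$ elsewhere, satisfies
\[
\sigma(S_{\tilde v}\cap\de B_\rho)\le\omega:=\frac C{r'-r}\,\big|\{u\ne v\}\cap B_{r'}\setminus B_r\big|.
\]
If $u$ is a $\Lambda$-minimizer, then $\F(u;B_\rho)\le\F(v;B_\rho)+\omega+\Lambda$.
\end{lemma}

\begin{proof}
Let $A$ be the union of $S_u$ and of the set where $\{u\ne v\}$ does not have density $0$. Then $S_{\tilde v}\subset A$ for every $\rho$, and $A$ differs from $\{u\neq v\}$ by a null set. Apply~\eqref{eq:eil} to $A\cap B_{r'}\setminus B_r$.
\end{proof}

\subsection{Linear estimates}

By H\"ormander's theorem~\cite{Ho} and the Poincar\'e inequality, weak solutions of $\Delta f=0$ or $\Delta_0\phi=0$ are smooth. Their derivatives of positive order are locally bounded by the $L^2$ norm of the horizontal gradient. We need the same fact for the Neumann problem. It is of the type treated in~\cite{KN}, and we give a direct proof.

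\begin{lemma}\label{lem:neu}
Let $f,\nabla f\in L^2(B_1\cap H)$ satisfy $\int_H\langle\nabla f,\nabla\zeta\rangle=0$ for all $\zeta\in C_c^\infty(B_1)$. Then $f$ is smooth in $B_1\cap\overline H$. Each derivative of positive order is bounded in $B_{1/2}\cap H$ by $C\|\nabla f\|_{L^2(B_1\cap H)}$, with $C$ depending only on $n$ and on the order.
\end{lemma}

\begin{proof}
Left translations by elements of $\W$ preserve $H$ and commute with $\nabla$. Their generators $Z$ span the tangent spaces of the planes $\{x_1=s\}$. They are combinations of $\nabla_s$ and $\de_t$ with polynomial coefficients. Averaging translates of $f$, we may assume that all iterated derivatives $Z^If$ are solutions of the same kind.

Let $\eta\in C_c^\infty(B_1)$ and let $\|\cdot\|$ be the norm of $L^2(B_1\cap H)$. Every solution $v$ satisfies $\|\eta\nabla v\|\le2\|v\nabla\eta\|$. We write $4\de_tf=Y_2X_2f-X_2Y_2f$ and integrate by parts along the tangential fields $X_2,Y_2$. This gives
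\[
\|\eta\,\de_tf\|^2\le C\|\nabla f\|\big(\|\eta^2\nabla\de_tf\|+\|\eta\,\de_tf\|\big)\le C\|\nabla f\|\,\|\eta\,\de_tf\|.
\]
Thus $Zf$, and then $\nabla Zf$, are locally bounded in $L^2$ by $C\|\nabla f\|$. By iteration, the same holds for $Z^If$ and $\de_sZ^If$, $|I|\ge1$. The equation $\de_s^2f=-\nabla_s\cdot\nabla_sf$ bounds the remaining derivatives, and the Sobolev embedding concludes the proof.
\end{proof}

\section{Level set estimates}

The two lemmas of this section replace the Sobolev inequality, which is not available on either side of a rough boundary. The first is an isoperimetric inequality in which the part of the boundary lying on $\de^*E$ is paid for by the excess of $E$.

\begin{lemma}\label{lem:iso}
Let $0<r<r'$. There is $\kappa=\kappa(n,r'-r)>0$ for which the following holds. Let $E$ and $A$ have locally finite perimeter in $B_{r'}$, with $A\subset E$ or $A\cap E=\emptyset$. If $|A\cap B_{r'}|\le\kappa$, then
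\[
|A\cap B_r|^{1-1/Q}\le C(n)\Big(\sigma\big(B_{r'}\cap\de^*A\setminus\de^*E\big)+\x_E(B_{r'})\Big).
\]
\end{lemma}

\begin{proof}
Let $X$ be the sum in brackets, $A_\rho=A\cap B_\rho$ and $V(\rho)=|A_\rho|$. By~\eqref{eq:eil}, we have $\sigma(\de^*A_\rho\cap\de B_\rho)\le CV'(\rho)$ for a.e.\ $\rho<r'$. Since $A_\rho$ is bounded, $\int\nu^1_{A_\rho}\,d\mu_{A_\rho}=0$. Therefore, by~\eqref{eq:loc},
\[
V(\rho)^{1-1/Q}\le C\mu_{A_\rho}(\He^n)=C\int(1\mp\nu^1_{A_\rho})\,d\mu_{A_\rho}\le C_0\big(X+V'(\rho)\big),
\]
where the upper sign is used if $A\subset E$. If $V(r)^{1-1/Q}>2C_0X$, then $(V^{1/Q})'\ge c(n)$ a.e.\ on $(r,r')$. This is impossible if $\kappa<(c(n)(r'-r))^Q$.
\end{proof}

\begin{lemma}\label{lem:tail}
For every $d>2$ there are an integer $N$ and $\gamma>0$ for which the following holds. Let $1\le\lambda_0\le\lambda_1$ and $\delta\ge0$. Let $V_0,\dots,V_N\colon[\lambda_0,\infty)\to[0,M]$ satisfy
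\[
V_{j+1}(2\lambda)\le M\Big(\big(\lambda^{-2}V_j(\lambda)\big)^{\frac d{2d-2}}+\delta\Big)\qquad\text{for }\lambda_0\le\lambda\le\lambda_1,\quad j<N.
\]
Then $V_N(\lambda)\le C(d,M,\lambda_0)(\lambda^{-2-\gamma}+\delta)$ on $[\lambda_0,\lambda_1]$.
\end{lemma}

\begin{proof}
Let $a_0=0$ and $a_{j+1}=\frac d{2d-2}(2+a_j)$. This sequence increases to $\frac{2d}{d-2}>2$. By Young's inequality, $(\lambda^{-2}\delta)^{d/(2d-2)}\le\lambda^{-2d/(d-2)}+\delta$. By induction, it follows that $V_j(\lambda)\le C(\lambda^{-a_j}+\delta)$ on $[\lambda_0,\lambda_1]$. Choose $N$ with $a_N>2$.
\end{proof}

\section{Harmonic approximation of the boundary}\label{sec:surf}

We now improve the excess of sets that minimize perimeter only up to an error smaller than the excess. No density estimate is assumed.

\begin{theorem}\label{th:surf}
Let $\eps_k\to0^+$ and let $E_k\to H$ be sets of finite perimeter in $B_1$ with $\x_{E_k}(B_1)\le\eps_k^2$. Assume that
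\begin{equation}\label{eq:asmin}
\x_{E_k}(B_1)\le\x_{F_k}(B_1)+o(\eps_k^2)
\end{equation}
for all sequences of sets of finite perimeter $F_k\to H$ with $F_k\sd E_k\subset B_{1/2}$. Then, along a subsequence, there are unit vectors $\nu_k$ such that
\[
\limsup_{k\to\infty}\eps_k^{-2}\,\x_{E_k,\nu_k}(B_\tau)\le C(n)\,\tau^{Q+1}\qquad\text{for }0<\tau\le\tau_0,
\]
where $\tau_0=\tau_0(n)\in(0,\frac12)$.
\end{theorem}

\begin{proof}
We argue in five steps and pass to subsequences without relabeling. Note first that $\mu_{E_k}=\x_{E_k}+\de_s\one_{E_k}$ converges weakly to $\mu_H$, which is the measure $dw$ on $\W$.

\step{Step 1: the height function}
Let $I=(-\frac12,\frac12)$. The negative part of $\de_s\one_{E_k}$ is at most $\x_{E_k}$. By one-dimensional slicing~\cite[Section~3.11]{AFP}, it counts the downward jumps of $\one_{E_k}$ on the lines $I\times\{w\}$. Hence there are $Z_k\subset D_{1/2}$, with $|Z_k|\le\eps_k^2$, and a measurable function $h_k\colon D_{1/2}\to\overline I$ such that
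\begin{equation}\label{eq:sections}
E_k=\{s>h_k(w)\}\qquad\text{a.e.\ in }I\times(D_{1/2}\setminus Z_k).
\end{equation}
Since $E_k\to H$, we have $h_k\to0$ in measure. Let $c_k\to0$ be a median of $h_k$ in $D_{1/4}$, and let $\phi_k=(h_k-c_k)/\eps_k$.

For every interval $J\subset I$ and $r\le\frac12$, we have
\[
\mu_{E_k}(J\times D_r)=(\x_{E_k}+\de_s\one_{E_k})(J\times D_r)\le2\eps_k^2+|\{h_k\in J\}\cap D_r|.
\]
By~\eqref{eq:CS}, the vector measures $N_k=\eps_k^{-1}\nu'_{E_k}\mu_{E_k}$ therefore satisfy
\begin{equation}\label{eq:Nk}
|N_k|(J\times D_r)\le2\big(\eps_k^2+|\{h_k\in J\}\cap D_r|\big)^{1/2}.
\end{equation}

\step{Step 2: higher integrability}
Let $N,\gamma$ be given by Lemma~\ref{lem:tail} with $d=Q-1$. Let $\lambda_k=\eps_k^{-2/(2+\gamma)}$, so that $\eps_k\lambda_k\to0$. We claim that, for large $k$,
\begin{equation}\label{eq:tail}
|\{|\phi_k|>\lambda\}\cap D_{1/4}|\le C\lambda^{-2-\gamma}\qquad\text{for }1\le\lambda\le\lambda_k.
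\end{equation}

Let $E_k^s=\{w:(s,w)\in E_k\}$, and let $P_k(s,r)$ be the total variation of $\nabla_s\one_{E_k^s}$ in $D_r$. Mollifying $\one_{E_k}$ by group convolution and using Fatou's lemma, we get
\begin{equation}\label{eq:slices}
\int_JP_k(s,r)\,ds\le\eps_k|N_k|(J\times D_r)
\end{equation}
for open intervals $J\subset I$.

Fix radii $\frac12=\rho_0>\dots>\rho_N=\frac14$. The shear $A_s\colon t\mapsto t-4sy_1$ of $\W$ preserves volume and satisfies $\nabla_0(\psi\circ A_s)=(\nabla_s\psi)\circ A_s$. Thus the relative isoperimetric inequality for $\nabla_s$ holds in the sets $A_s(D_r)$, with a constant independent of $s$. If $|s|$ is small, one of these sets lies between $D_{\rho_{j+1}}$ and $D_{\rho_j}$.

Let $1\le\lambda\le\lambda_k$ and $J=(c_k+\eps_k\lambda,c_k+2\eps_k\lambda)$. For a.e.\ $s\in J$, up to $Z_k$ and null sets, $E_k^s$ contains $\{\phi_k\le0\}$ and is disjoint from $\{\phi_k>2\lambda\}$. The first set fills at least half of $D_{1/4}$. Hence, for large $k$,
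\[
\big(|\{\phi_k>2\lambda\}\cap D_{\rho_{j+1}}|-\eps_k^2\big)_+^{1-1/d}\le CP_k(s,\rho_j).
\]
Let $V_j(\lambda)=|\{|\phi_k|>\lambda\}\cap D_{\rho_j}|+\eps_k^2$. By~\eqref{eq:Nk} and~\eqref{eq:slices}, the mean of the right-hand side over $J$ is at most $C\lambda^{-1}V_j(\lambda)^{1/2}$. The set $\{\phi_k<-2\lambda\}$ is treated in the same way. Lemma~\ref{lem:tail} now applies with $\delta=\eps_k^2=\lambda_k^{-2-\gamma}$ and gives~\eqref{eq:tail}.

\step{Step 3: compactness}
Fix $M\ge2$, let $J=(c_k-\eps_kM,c_k+\eps_kM)$, and define
\[
g_k(w)=M-\frac1{\eps_k}\int_J\one_{E_k}(s,w)\,ds,\qquad l_k(w)=\frac1{\eps_k}\int_Js\,\one_{E_k}(s,w)\,ds.
\]
Then $|g_k|\le M$, $g_k=T_M\phi_k$ outside $Z_k$, and $l_k\to0$ uniformly. Writing $\pi(s,w)=w$, we have, in the sense of distributions,
\begin{equation}\label{eq:gk}
\nabla_0g_k=-\pi_\#\big(N_k\res(J\times D_{1/2})\big)-4\,(\de_tl_k)\,e.
\end{equation}
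In particular, $X_2g_k$ and $Y_2g_k$ are bounded measures. A translation by $\xi$ in the variable $t$ is a commutator of the flows of $X_2$ and $Y_2$ for times of order $|\xi|^{1/2}$. Hence $g_k$ differs from its mollification in $t$ at scale $\xi$ by at most $C\xi^{1/2}$ in $L^1_{loc}$. For fixed $\xi$, by~\eqref{eq:gk}, these mollifications are locally bounded in the Euclidean $BV$ norm. Thus $g_k$ is precompact in $L^1(D_{1/4})$.

By a diagonal argument and~\eqref{eq:tail}, there is $\phi$ such that
\begin{equation}\label{eq:phiconv}
\phi_k\to\phi\ \text{ a.e.\ in }D_{1/4},\qquad T_{\lambda_k}\phi_k\to\phi\ \text{ in }L^p(D_{1/4})\ \text{ for }p<2+\gamma.
\end{equation}
By~\eqref{eq:Nk} and~\eqref{eq:tail}, the mass of $N_k$ in $(I\setminus J)\times D_{1/4}$ is at most $C/M$ for large $k$. Letting $k\to\infty$ and then $M\to\infty$ in~\eqref{eq:gk}, we find that $N_k$ converges weakly in $C_{1/4}$ to the measure $-\nabla_0\phi$ on $\W$.

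Let $\mathbf m$ be a weak limit of $\eps_k^{-2}\x_{E_k}$. For $\xi\in C_c(C_\rho;\R^{2n-1})$, integrate the inequality
\[
\eps_k^{-1}\langle\xi,\nu'_{E_k}\rangle-\tfrac12|\xi|^2\le\eps_k^{-2}(1-\nu^1_{E_k})
\]
with respect to $\mu_{E_k}$ over the support of $\xi$. Passing to the limit and taking the supremum over $\xi$, we obtain $\nabla_0\phi\in L^2(D_{1/4})$ and
\begin{equation}\label{eq:lower}
\frac12\int_{D_\rho}|\nabla_0\phi|^2\le\mathbf m(C_\rho)\le1\qquad\text{for }\rho\le\tfrac14.
\end{equation}

\step{Step 4: comparison}
We claim that, for $\rho<r_0$ and $\zeta\in C_c^\infty(D_\rho)$,
\begin{equation}\label{eq:claim}
\mathbf m(C_\rho)\le\frac12\int_{D_\rho}|\nabla_0(\phi+\zeta)|^2.
\end{equation}
Fix $\rho'\in(\rho,r_0)$, $\psi\in C_c^\infty(\W)$, and $a\in(0,\frac12)$ with $2a<\gamma$. Let $\chi\in C^\infty(\W;[0,1])$ be $0$ on $D_\rho$ and $1$ outside $D_{\rho'}$. Where it is finite, the barrier $b=(\chi/(1-\chi))^{1/a}$ has Euclidean gradient bounded by
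\begin{equation}\label{eq:barrier}
|\de b|\le C_\chi\,(b^{1-a}+b^{1+a}).
\end{equation}
We define
\[
b_k=\min\{b,\lambda_k\},\quad h_k^\pm=c_k+\eps_k(\psi_k\pm b_k),\quad \widetilde E_k=\big(E_k\cap\{s>h_k^-\}\big)\cup\{s>h_k^+\},
\]
where $\psi_k-\psi$ is a constant in $(0,\frac1k)$. By~\eqref{eq:sections} and Fubini's theorem, we can choose this constant so that the following holds for a.e.\ $w\in D_{1/4}\setminus Z_k$. At the point $(h_k^\pm(w),w)$, the set $E_k$ has density $1$ if $h_k^\pm(w)>h_k(w)$, and density $0$ if $h_k^\pm(w)<h_k(w)$. The functions $h_k^\pm$ are Lipschitz and tend to $0$ uniformly. Since $2a<\gamma$, we also have $\eps_k\|\de b_k\|_\infty\to0$.

We estimate the excess of $\widetilde E_k$ in $C_{1/4}$. In the open band $\{h_k^-<s<h_k^+\}$, which does not meet $C_\rho$, this set agrees with $E_k$. The rest of $\de^*\widetilde E_k$ lies on the graphs of $h_k^\pm$ and, by~\eqref{eq:loc}, has their normal. Let $\Gamma_k$ be the excess of this part in $C_{1/4}$.

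Over $\{b=0\}$ the two graphs coincide and count once. Over $\{b>0\}$, a point of the upper graph where $E_k$ has density $1$ is not in $\de^*\widetilde E_k$. Neither is a point of the lower graph where $E_k$ has density $0$. Thus, over $\{b>0\}$, only the points above $Z_k\cup\{|\phi_k-\psi_k|\ge b_k\}$ contribute. We use~\eqref{eq:graph} and distinguish three regions.
\begin{itemize}
\item The set $Z_k$ contributes at most $C\eps_k^2(1+\|\de b_k\|_\infty^2)|Z_k|=o(\eps_k^2)$.
\item Outside $D_{\rho'}$ we have $b_k=\lambda_k$, and the measure of the contributing set tends to $0$. The contribution is again $o(\eps_k^2)$.
\item On the remaining part of $D_{\rho'}\setminus D_\rho$ we have $b_k\le\min\{|\phi_k-\psi_k|,\lambda_k\}$. By~\eqref{eq:phiconv}, this bound converges to $|\phi-\psi|$ in $L^{2+2a}$.
\end{itemize}
By~\eqref{eq:barrier}, we conclude that
\begin{equation}\label{eq:Gamma}
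\begin{split}
\limsup_{k\to\infty}\frac{\Gamma_k}{\eps_k^2}\le{}&\frac12\int_{D_\rho}|\nabla_0\psi|^2+2\int_{D_{\rho'}\setminus D_\rho}|\nabla_0\psi|^2\\
&+C_\chi\int_{D_{\rho'}\setminus D_\rho}\big(|\phi-\psi|^{2-2a}+|\phi-\psi|^{2+2a}\big).
\end{split}
\end{equation}

We now glue $\widetilde E_k$ to $E_k$. For $\lambda\in(\lambda_k/4,\lambda_k/2)$, let
\[
A_k^+=\{s>c_k+\eps_k\lambda\}\setminus E_k,\qquad A_k^-=\{s<c_k-\eps_k\lambda\}\cap E_k.
\]
A point outside $B_{2r_0}$ has $w\notin D_{\rho'}$ or $|s|\ge r_0$. Hence $(\widetilde E_k\sd E_k)\setminus B_{2r_0}\subset A_k^+\cup A_k^-$ for large $k$. We have $|A_k^\pm\cap B_1|\to0$. By~\eqref{eq:sections} and~\eqref{eq:tail}, for a.e.\ $\lambda$,
\[
\sigma\big(B_{4r_0}\cap\de^*A_k^\pm\setminus\de^*E_k\big)\le|Z_k|+|\{|\phi_k|\ge\lambda\}\cap D_{1/4}|\le C\eps_k^2.
\]
Lemma~\ref{lem:iso} gives $|A_k^\pm\cap B_{3r_0}|\le C\eps_k^{2Q/(Q-1)}=o(\eps_k^2)$. By Lemma~\ref{lem:glue}, there are $R_k\in(2r_0,3r_0)$ such that $F_k=(\widetilde E_k\cap B_{R_k})\cup(E_k\setminus B_{R_k})$ has perimeter $o(\eps_k^2)$ on $\de B_{R_k}$.

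We insert $F_k$ in~\eqref{eq:asmin}. Cancelling the contributions of the band and of the exterior of $B_{R_k}$, we get $\x_{E_k}(C_\rho)\le\Gamma_k+o(\eps_k^2)$. Thus $\mathbf m(C_\rho)$ is at most the right-hand side of~\eqref{eq:Gamma}. By convolution in $\W$, we can let $\psi\to\phi+\zeta$ in $L^{2+2a}(D_{\rho'})$, with convergence of $\nabla_0\psi$ in $L^2(D_{\rho'})$. The last integral in~\eqref{eq:Gamma} disappears. Letting $\rho'\to\rho$, we obtain~\eqref{eq:claim}.

\step{Step 5: tilting}
By~\eqref{eq:lower} and~\eqref{eq:claim}, we have $\Delta_0\phi=0$ in $D_{r_0}$ and $\mathbf m(C_\rho)=\frac12\int_{D_\rho}|\nabla_0\phi|^2$ for $\rho<r_0$. Let $\xi=\nabla_0\phi(0)$, $\vartheta_k=(1+\eps_k^2|\xi|^2)^{-1/2}$ and $\nu_k=\vartheta_k(1,-\eps_k\xi)$. Then
\[
\x_{E_k,\nu_k}=\x_{E_k}+(1-\vartheta_k)\,\de_s\one_{E_k}+\vartheta_k\eps_k^2\langle\xi,N_k\rangle.
\]
So $\eps_k^{-2}\x_{E_k,\nu_k}$ converges weakly in $C_{1/4}$ to $\mathbf m+(\frac12|\xi|^2-\langle\xi,\nabla_0\phi\rangle)\mu_H$. For $\rho\le r_0/2$, this measure gives $C_\rho$ the mass
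\[
\frac12\int_{D_\rho}|\nabla_0\phi-\nabla_0\phi(0)|^2\le C(n)\rho^{Q+1}.
\]
Since $\overline B_\tau\subset C_{\tau/(16r_0)}$, the theorem follows.
\end{proof}

\section{Harmonic approximation of the function}

We turn to the Dirichlet energy. Throughout this section, $u_k\in\SB(B_1)$, the sets $E_k$ have finite perimeter in $B_1$, and $\eps_k>0$ is a bounded sequence such that
\begin{equation}\label{eq:hyp}
\theta_k:=\sigma(B_1\cap S_{u_k}\setminus\de^*E_k)+\x_{E_k}(B_1)\to0,\qquad\int_{B_1}|\nabla u_k|^2+\theta_k\le\eps_k^2.
\end{equation}
We consider two cases. Either $E_k\to H$, and then we let $B^\pm=B_1\cap\{\pm x_1>0\}$; or $E_k=B_1$ for all $k$, and then $B^+=B_1$ and $B^-=\emptyset$.

\begin{lemma}\label{lem:comp}
Along a subsequence, there are constants $c_k^\pm$, numbers $\lambda_k\to\infty$ and a function $f$, with $\nabla f\in L^2(B^+\cup B^-)$, for which the following holds. Let $c_k$ be equal to $c_k^+$ on $E_k$ and to $c_k^-$ elsewhere, and let $f_k=(u_k-c_k)/\eps_k$. Then, for every $r<1$,
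\begin{gather}
T_{\lambda_k}f_k\to f\ \text{ in }L^2(B_r),\qquad|\{|f_k|>\lambda_k\}\cap B_r|=o(\eps_k^2),\label{eq:fconv}\\
\int_{B_r}|\nabla f|^2\le\liminf_{k\to\infty}\eps_k^{-2}\int_{B_r}|\nabla u_k|^2.\label{eq:lsc}
\end{gather}
\end{lemma}

\begin{proof}
Since $\mu_{E_k}=\x_{E_k}+\de_s\one_{E_k}$, the measures $\mu_{E_k}$ tend to $0$ on compact subsets of $B^\pm$. By~\eqref{eq:hyp}, so do the measures $\sigma\res S_{u_k}$. Let $c_k^\pm$ be a median of $u_k$ in a fixed ball compactly contained in $B^\pm$.

For each $M$, the functions $T_M((u_k-c_k^\pm)/\eps_k)$ are bounded in $BV_{loc}(B^\pm)$. The singular parts of their derivatives tend to $0$, and their gradients are bounded in $L^2$. By a diagonal argument, $f_k$ converges a.e.\ to a function $f$ with values in $[-\infty,\infty]$, whose truncations satisfy~\eqref{eq:lsc}. By the choice of the medians and the Poincar\'e inequality along chains of balls, $T_Mf$ is bounded in $L^1_{loc}(B^\pm)$ uniformly in $M$. Hence $f$ is finite a.e.\ and satisfies~\eqref{eq:lsc}.

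Let $N,\gamma$ be given by Lemma~\ref{lem:tail} with $d=Q$. Fix radii $1=\rho_0>\dots>\rho_N=r$ and let $V_j(\lambda)=|\{|f_k|>\lambda\}\cap B_{\rho_j}|$. By the a.e.\ convergence, there is $\lambda_0\geq1$ such that, for large $k$, the value $V_0(\lambda_0)$ is below the constants $\kappa$ of Lemma~\ref{lem:iso} for these radii.

Let $\lambda\ge\lambda_0$. We have $S_{f_k}\subset S_{u_k}\cup\de^*E_k$. By~\eqref{eq:coarea}, there is $\xi\in(\lambda,2\lambda)$ such that $A=\{|f_k|>\xi\}$ satisfies
\[
\sigma\big(B_{\rho_j}\cap\de^*A\setminus(S_{u_k}\cup\de^*E_k)\big)\le\lambda^{-1}V_j(\lambda)^{1/2}.
\]
Applying Lemma~\ref{lem:iso} to $A\cap E_k$ and to $A\setminus E_k$, we get
\[
V_{j+1}(2\lambda)^{1-1/Q}\le C\big(\lambda^{-1}V_j(\lambda)^{1/2}+\theta_k\big).
\]
Define $\lambda_k$ by $\lambda_k^{-2-\gamma}=\theta_k^{Q/(Q-1)}+\eps_k^2/k$, a quantity that is $o(\eps_k^2)$. Lemma~\ref{lem:tail} gives $V_N(\lambda)\le C\lambda^{-2-\gamma}$ for $\lambda\le\lambda_k$. With the a.e.\ convergence, this proves~\eqref{eq:fconv}.
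\end{proof}

\begin{theorem}\label{th:bulk}
Assume in addition that $u_k$ is a $\Lambda_k$-minimizer in $B_1$ and that
\begin{equation}\label{eq:holes}
\Lambda_k+\sigma(B_1\cap\de^*E_k\setminus S_{u_k})=o(\eps_k^2).
\end{equation}
Then, along the subsequence of Lemma~\ref{lem:comp}, for $\tau\le\frac12$ we have
\begin{equation}\label{eq:bulkdecay}
\limsup_{k\to\infty}\eps_k^{-2}\Big(\int_{B_\tau}|\nabla u_k|^2+\sigma\big((S_{u_k}\sd\de^*E_k)\cap B_\tau\big)\Big)\le C_1(n)\,\tau^Q.
\end{equation}
If $E_k\to H$, then the sets $E_k$ also satisfy~\eqref{eq:asmin}.
\end{theorem}

\begin{proof}
Fix $\rho<1$ and $\zeta^\pm\in C_c^\infty(B_\rho)$, and let $\zeta=\zeta^\pm$ on $B^\pm$. Let $F_k$ be sets of finite perimeter with $F_k\sd E_k\subset B_\rho$ and $|F_k\sd E_k|\to0$. We claim that
\begin{equation}\label{eq:compare}
\begin{split}
\int_{B_\rho}|\nabla u_k|^2+\sigma(B_\rho\cap S_{u_k}\setminus\de^*E_k)&+\x_{E_k}(B_1)-\x_{F_k}(B_1)\\
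&\le\eps_k^2\int_{B_\rho}|\nabla(f+\zeta)|^2+o(\eps_k^2).
\end{split}
\end{equation}

Fix $\rho<\rho'<\rho''<1$ and $\eta\in C_c^\infty(B_{\rho'};[0,1])$ with $\eta=1$ near $\overline B_\rho$. Let $\psi^\pm\in C^\infty(\He^n)$ and $\psi=\psi^\pm$ on $B^\pm$. Let $g_k$ be equal to $c_k^++\eps_k\psi^+$ on $F_k$ and to $c_k^-+\eps_k\psi^-$ elsewhere. We set
\[
\bar u_k=c_k+\eps_kT_{\lambda_k}f_k,\qquad v_k=(1-\eta)\bar u_k+\eta g_k.
\]
By Lemma~\ref{lem:glue} and~\eqref{eq:fconv}, there are $R_k\in(\rho',\rho'')$ such that
\begin{equation}\label{eq:uv}
\F(u_k;B_{R_k})\le\F(v_k;B_{R_k})+o(\eps_k^2).
\end{equation}

The set $S_{v_k}$ is contained in $\de^*F_k$ inside $\overline B_\rho$, and in $S_{u_k}\cup\de^*E_k$ outside. Moreover, $\de_s(\one_{E_k}-\one_{F_k})$ has total mass zero, so $(\mu_{E_k}-\mu_{F_k})(\overline B_\rho)=(\x_{E_k}-\x_{F_k})(B_1)$. By~\eqref{eq:holes}, it follows that
\[
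\sigma(S_{u_k}\cap B_{R_k})-\sigma(S_{v_k}\cap B_{R_k})\ge\sigma(B_\rho\cap S_{u_k}\setminus\de^*E_k)+(\x_{E_k}-\x_{F_k})(B_1)-o(\eps_k^2).
\]

On the support of $\nabla\eta$ we have $F_k=E_k$, so $(g_k-\bar u_k)/\eps_k\to\psi-f$ in $L^2$ there. Let $\omega=\|(\psi-f)\nabla\eta\|_{L^2}$. By convexity and $|\nabla\bar u_k|\le|\nabla u_k|$,
\begin{equation}\label{eq:convex}
\int_{B_{R_k}}|\nabla v_k|^2\le\int_{B_{R_k}}(1-\eta)|\nabla u_k|^2+\eps_k^2\Big(\int\eta|\nabla\psi|^2+C(\omega+\omega^2)+o(1)\Big),
\end{equation}
where $C$ depends only on a bound for $\int\eta|\nabla\psi|^2$.

We can let $\psi^\pm\to f+\zeta^\pm$ in $L^2(B^\pm\cap B_{\rho'})$, together with the horizontal gradients. Indeed, for small $\xi>0$ the left translate $f((\pm\xi e_1)*\cdot)$ is defined near the closure of this set, and it can be mollified there. Then $\omega\to0$. Inserting the two estimates in~\eqref{eq:uv} and letting $\rho'\to\rho$, we obtain~\eqref{eq:compare}.

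We now take $F_k=E_k$. By~\eqref{eq:lsc} and~\eqref{eq:compare}, $f$ minimizes the Dirichlet integral in $B^\pm$, with no constraint on $\W$. By Lemma~\ref{lem:neu}, or by the interior estimate, $\int_{B_\tau}|\nabla f|^2\le C_1\tau^Q$. Thus~\eqref{eq:compare} with $\zeta=0$ and $\rho=\tau$ gives~\eqref{eq:bulkdecay}. Finally,~\eqref{eq:asmin} follows from~\eqref{eq:lsc} and~\eqref{eq:compare} with $\zeta=0$, $\rho=\frac12$ and general $F_k$.
\end{proof}

\section{Density and flatness of the jump set}

In this section we derive the density bound, by the iteration of~\cite{DCL}, and two of its consequences.

\begin{proposition}\label{prop:dens}
There is $\theta_0=\theta_0(n)>0$ such that, if $u$ is a $\Lambda$-minimizer in $B_r(p)$, $p\in K$ and $\Lambda r^\beta\le\theta_0$, then
\[
\sigma(S_u\cap B_r(p))\ge\theta_0r^{Q-1}.
\]
In particular, $\sigma(K\setminus S_u)=0$ for every $\Lambda$-minimizer.
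\end{proposition}

\begin{proof}
Fix $\tau\le\frac12$ with $C_1\tau\le\frac14$. There is $\kappa\in(0,1)$ such that every $\Lambda$-minimizer in $B_1$ with $\Lambda\le1$ and $\sigma(S_u\cap B_1)\le\kappa$ satisfies
\begin{equation}\label{eq:DCL}
\tau^{1-Q}\F(u;B_\tau)\le\tfrac12\F(u;B_1)+\Lambda/\kappa.
\end{equation}
Indeed, counterexamples $u_k$ for $\kappa=1/k$ would contradict Theorem~\ref{th:bulk} with $E_k=B_1$ and $\eps_k^2=\F(u_k;B_1)$. This sequence is bounded by~\eqref{eq:upper}.

Suppose that $\sigma(S_u\cap B_r(p))<\theta_0r^{Q-1}$. For $q\in B_{r/2}(p)$, let $\rho_j=\tau^jr/2$ and $a_j=\rho_j^{1-Q}\F(u;B_{\rho_j}(q))$. By~\eqref{eq:upper}, there is $J=J(n)$ with $2^{-J}a_0\le\kappa/2$. Choose $\theta_0\le\kappa^2/4$ so small that~\eqref{eq:DCL} applies at the scales $\rho_j$ with $j<J$. Then $a_J\le\kappa$. By induction,~\eqref{eq:DCL} applies at all later scales, and $a_j\to0$.

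Thus $\sigma\res S_u$ has density zero everywhere in $B_{r/2}(p)$, and so it vanishes there. By the Poincar\'e inequality, the mean oscillation of $u$ on $B_{\rho_j}(q)$ is at most $C\rho_j^{1/2}$ for large $j$. Hence $q\notin S_u$, which contradicts $p\in K$. The last assertion follows because $\sigma\res S_u$ has density zero $\sigma$-a.e.\ outside $S_u$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $u_k$ be $\Lambda_k$-minimizers in $B_1$ with $\Lambda_k\to0$ and $0\in K_{u_k}$. Assume that $\sigma((S_{u_k}\sd\de^*E_k)\cap B_1)+\x_{E_k}(B_1)\to0$. Then $E_k\to H$, and $K_{u_k}$ converges to $\W$ in $B_1$ in the sense of Kuratowski.
\end{lemma}

\begin{proof}
The perimeters of $E_k$ are bounded, so a subsequence converges to a set $E$. By~\eqref{eq:CS}, we have $\nabla_s\one_E=0$, and hence $\de_t\one_E=0$. Also, $\de_s\one_E\ge0$. Thus $E=\{x_1>a\}\cap B_1$ for some $a\in[-1,1]$. The measures $\mu_{E_k}$ and $\sigma\res S_{u_k}$ converge weakly to $\de_s\one_E$. By Proposition~\ref{prop:dens}, the sets $K_{u_k}$ converge to the support of this measure. Since $0\in K_{u_k}$, we get $a=0$.
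\end{proof}

\begin{lemma}\label{lem:two}
Let $u_k$ be $\Lambda_k$-minimizers in $B_1$ with $\Lambda_k\to0$. Let $g_k$ be equal to a constant $c_k^+$ on $H$ and to a constant $c_k^-$ elsewhere. If $u_k-g_k\to0$ in measure in $B_1$, then $\e(u_k,0,\frac12)\to0$. If also $c_k^+-c_k^-\to0$, then $0\notin K_{u_k}$ for large $k$.
\end{lemma}

\begin{proof}
Take $\rho<\rho'<\rho''$ and $\eta$ as in the proof of Theorem~\ref{th:bulk}. We have $T_1(u_k-g_k)\to0$ in $L^2$. Lemma~\ref{lem:glue}, applied to $v_k=g_k+(1-\eta)T_1(u_k-g_k)$, gives
\begin{equation}\label{eq:twoval}
\F(u_k;B_\rho)\le\sigma(S_{g_k}\cap B_{\rho''})+o(1).
\end{equation}
If $c_k^+-c_k^-\to0$, we can take $g_k$ constant. Then $\F(u_k;B_\rho)\to0$, and both conclusions follow, the second by Proposition~\ref{prop:dens}.

Otherwise, passing to a subsequence and changing signs, we can assume $c_k^+-c_k^-\ge3a>0$. By~\eqref{eq:coarea}, there are $\xi_k\in(c_k^-+a,c_k^-+2a)$ such that the sets $E_k=\{u_k>\xi_k\}$ satisfy $\sigma(\de^*E_k\setminus S_{u_k})\to0$ in $B_1$. Moreover, $E_k\to H$. By lower semicontinuity and~\eqref{eq:twoval},
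\[
\mu_H(B_\rho)\le\liminf\mu_{E_k}(B_\rho)\le\limsup\F(u_k;B_\rho)\le\mu_H(B_\rho)\qquad\text{for all }\rho<1.
\]
Hence the first two terms in~\eqref{eq:exc} tend to $0$ in $B_{1/2}$, and $\mu_{E_k}\to\mu_H$ weakly. Therefore $\x_{E_k}=\mu_{E_k}-\de_s\one_{E_k}$ tends weakly to $0$ as well.
\end{proof}

\section{Partial regularity}

The goal of this section is the following theorem, from which Theorem~\ref{th:A} follows with $\beta=1$.

\begin{theorem}\label{th:main}
Let $u$ be a $\Lambda$-minimizer in $\Omega\subset\He^n$, $n\ge2$. Let $\Sigma$ be the set of points $p\in K$ where $\e(u,p,r)$ does not tend to $0$ as $r\to0$. Then $\Sigma$ is relatively closed and $\dim\Sigma\le Q-1-\delta$, with $\delta=\delta(n,\beta)>0$. The set $K\setminus\Sigma$ is an $H$-regular hypersurface whose normal is locally $\alpha$-H\"older continuous for every $\alpha<\beta/2$.
\end{theorem}

We first prove the decay of the excess, then a regularity criterion, and finally the porosity of $\Sigma$.

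\begin{proposition}[Excess decay]\label{prop:decay}
There is $C_2=C_2(n)$ such that, for each $\tau\le\tau_0/2$, the following holds for some $\kappa>0$. If $u$ is a $\Lambda$-minimizer in $B_r(p)$, $p\in K$ and $\e(u,p,r)\le\kappa$, then
\[
\e(u,p,\tau r)\le C_2\,\tau\,\e(u,p,r)+\Lambda r^\beta/\kappa.
\]
\end{proposition}

\begin{proof}
We may take $p=0$ and $r=2$. Let $u_k$ be counterexamples for $\kappa=1/k$, and let $\eps_k^2=2^{Q+1}\e(u_k,0,2)$. Since $\e(u_k,0,2\tau)\le\tau^{1-Q}\e(u_k,0,2)$, we have $\eps_k\to0^+$ and $\Lambda_k=o(\eps_k^2)$. After rotations, there are sets $E_k$ for which the quantity in braces in~\eqref{eq:exc}, with $\nu=e_1$ and $B=B_2$, is at most $\eps_k^2/2$. By Lemma~\ref{lem:flat}, $E_k\to H$.

We replace $E_k$ with a level set in order to obtain~\eqref{eq:holes}. Apply Lemma~\ref{lem:comp} in $B_2$. Since $|T_{\lambda_k}f_k|^2$ is equi-integrable and $\eps_k\to0$, from~\eqref{eq:fconv} we get
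\begin{equation}\label{eq:middle}
|\{|u_k-c_k|\ge a\}\cap B_{3/2}|=o(\eps_k^2)\qquad\text{for every }a>0.
\end{equation}
By Lemma~\ref{lem:two} and $0\in K_{u_k}$, we can assume, changing signs if needed, that $c_k^+-c_k^-\ge3a>0$. By~\eqref{eq:coarea},~\eqref{eq:middle} and the Cauchy--Schwarz inequality, there are $\xi_k\in(c_k^-+a,c_k^-+2a)$ such that the sets $E_k'=\{u_k>\xi_k\}$ satisfy
\[
\sigma(B_{3/2}\cap\de^*E_k'\setminus S_{u_k})=o(\eps_k^2),\qquad|(E_k'\sd E_k)\cap B_{3/2}|=o(\eps_k^2).
\]
For any set $E$ we have the identity
\[
\sigma\res(S_{u_k}\setminus\de^*E)+\x_E=\sigma\res(S_{u_k}\cup\de^*E)-\de_s\one_E.
\]
Test it with $\eta\in C_c^\infty(B_{3/2};[0,1])$ equal to $1$ on $B_1$. The result for $E_k'$ exceeds the result for $E_k$ by at most $o(\eps_k^2)$. Hence $E_k'$ satisfies~\eqref{eq:hyp} and~\eqref{eq:holes} in $B_1$.

We apply Theorem~\ref{th:bulk} and then Theorem~\ref{th:surf} to $E_k'$. Along a subsequence, they give
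\[
\limsup\eps_k^{-2}\,\e(u_k,0,2\tau)\le C(n)(\tau+\tau^2).
\]
This is a contradiction if $C_2(n)$ is large enough.
\end{proof}

\begin{proposition}[Regularity criterion]\label{prop:eps}
Let $0<\alpha<\beta/2$. There is $\eps_0=\eps_0(n,\alpha,\beta)>0$ for which the following holds. Let $u$ be a $\Lambda$-minimizer in $B_r(p)$ with $p\in K$ and
\[
\e(u,p,r)+\Lambda r^\beta\le\eps_0.
\]
Then $K\cap B_{r/8}(p)$ is an $H$-regular hypersurface with $\alpha$-H\"older normal. Moreover,
\begin{equation}\label{eq:power}
\e(u,q,\rho)\le C\eps_0(\rho/r)^{2\alpha}\qquad\text{for }q\in K\cap B_{r/2}(p),\quad\rho\le r/2.
\end{equation}
\end{proposition}

\begin{proof}
We take $r=1$. Choose $\tau$ with $C_2\tau\le\tau^{2\alpha}$, let $\kappa$ be given by Proposition~\ref{prop:decay}, and choose $M$ with $\kappa^{-1}+M\tau^\beta\le M\tau^{2\alpha}$. The function $\Psi(\rho)=\e(u,q,\rho)+M\Lambda\rho^\beta$ satisfies $\Psi(\tau\rho)\le\tau^{2\alpha}\Psi(\rho)$ whenever $\Psi(\rho)\le\kappa$. Since $\Psi(\frac12)\le C\eps_0$, iteration gives~\eqref{eq:power}.

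For each $q,\rho$, choose a set $E(q,\rho)$ and a direction $\nu(q,\rho)$ that realize~\eqref{eq:power} with $2C$ in place of $C$. Suppose that $B_{\rho'}(q')\subset B_\rho(q)$ and $\rho'\ge\rho/2$. By Proposition~\ref{prop:dens}, the boundaries of the two sets share a part of measure at least $c\rho^{Q-1}$ in $B_{\rho'}(q')$. By~\eqref{eq:loc},
\[
\min_\pm|\nu(q,\rho)\pm\nu(q',\rho')|\le C\sqrt{\eps_0}\,\rho^\alpha.
\]
Hence, up to sign, $\nu(q,\rho)$ converges uniformly on $K'=K\cap\overline B_{1/8}(p)$ to a vector $\nu(q)$. For small $\eps_0$ we can fix the sign by $\langle\nu(q),\nu(p)\rangle>0$. Then $|\nu(q)-\nu(q')|\le C\sqrt{\eps_0}\,d(q,q')^\alpha$ on $K'$.

By Lemma~\ref{lem:flat}, if $q_k\to q$ in $K'$ and $\rho_k\to0$, then
\begin{equation}\label{eq:kur}
\delta_{1/\rho_k}(q_k^{-1}*K)\to\de H_{\nu(q)}\qquad\text{in }B_1\text{, in the sense of Kuratowski.}
\end{equation}
In particular, $\langle\nu(q),z'-z\rangle=o(d(q,q'))$ uniformly for $q=(z,t)$ and $q'=(z',t')$ in $K'$. This is the hypothesis of the Whitney extension theorem of~\cite{FSSC} for the values $0$ and the gradient $\nu$. It yields a continuous function $\Phi$ on $\He^n$, with $\nabla\Phi$ continuous, such that $\Phi=0$ and $\nabla\Phi=\nu$ on $K'$.

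It remains to show that $\{\Phi=0\}\subset K$ near each $q\in K\cap B_{1/8}(p)$. If not, there are $q_k'\to q$ with $\Phi(q_k')=0$ and $q_k'\notin K$. Let $q_k\in K$ be nearest to $q_k'$, and let $\rho_k=2d(q_k,q_k')$. The points $\delta_{1/\rho_k}(q_k^{-1}*q_k')$ have distance $\frac12$ from $0$ and from the sets in~\eqref{eq:kur}. By the continuity of $\nabla\Phi$, their limit points lie on $\de H_{\nu(q)}$. This contradicts~\eqref{eq:kur}.
\end{proof}

\begin{proposition}[Porosity]\label{prop:por}
There is $c=c(n,\beta)\in(0,1)$ such that, if $u$ is a $\Lambda$-minimizer in $B_r(p)$, $p\in K$ and $\Lambda r^\beta\le c$, then $B_{cr}(q)\cap\Sigma=\emptyset$ for some $q\in K\cap B_{r/2}(p)$.
\end{proposition}

\begin{proof}
Otherwise there are $\Lambda_k$-minimizers $u_k$ in $B_1$, with singular sets $\Sigma_k$, such that
\begin{equation}\label{eq:dense}
\Lambda_k\to0,\qquad0\in K_{u_k},\qquad\sup\{\dist(q,\Sigma_k):q\in K_{u_k}\cap B_{1/2}\}\to0.
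\end{equation}

\step{Step 1: reduction to small gradient}
For $\rho\le\frac14$, let $A_\rho$ be the $\rho$-neighbourhood of $K_{u_k}\cap B_{1/4}$. By~\eqref{eq:upper} and Proposition~\ref{prop:dens}, we have $|A_\rho|\le C\rho$, and $A_\rho$ contains at least $c\rho^{1-Q}$ disjoint balls $B_\rho(q)$ with $q\in K_{u_k}\cap B_{1/4}$.

Let $J\ge4$ be an integer. For one of the radii $\rho=J^{-1},\dots,J^{-J}$, we have $\int_{A_\rho\setminus A_{\rho/J}}|\nabla u_k|^2\le C/J$. The Cauchy--Schwarz inequality on $A_{\rho/J}$ and on $A_\rho\setminus A_{\rho/J}$ gives $\int_{A_\rho}|\nabla u_k|\le C(\rho/J)^{1/2}$. Thus one of the balls satisfies
\[
\int_{B_1}|\nabla(u_k)_{q,\rho}|=\rho^{\frac12-Q}\int_{B_\rho(q)}|\nabla u_k|\le CJ^{-1/2}.
\]
If $J=J_k\to\infty$ slowly, the rescaled functions still satisfy~\eqref{eq:dense}. So we may assume that $\int_{B_1}|\nabla u_k|\le a_k^2$, with $a_k\to0^+$.

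\step{Step 2: the limit partition}
By~\eqref{eq:coarea}, choose levels $\xi_i\in(ia_k,(i+1)a_k)$, $i\in\mathbb Z$, such that $\sum_i\sigma(\de^*\{u_k>\xi_i\}\setminus S_{u_k})\le a_k$ in $B_1$. List the sets $\{\xi_i<u_k\le\xi_{i+1}\}$ as $P_{k,1},P_{k,2},\dots$, by decreasing volume. Up to a $\sigma$-null set, each point lies on at most two of their boundaries, since they have density $\frac12$ there. Hence
\begin{equation}\label{eq:part}
\sum_i\mu_{P_{k,i}}(B_1)\le C,\qquad\sum_i\mu_{P_{k,i}}(B_1\setminus S_{u_k})\le2a_k.
\end{equation}
By the relative isoperimetric inequality, $\sum_{i>N}|P_{k,i}|\le CN^{-1/Q}$. Thus, along a subsequence, $P_{k,i}\to P_i$, where the sets $P_i$ partition $B_1$ and $\sum_i\mu_{P_i}(B_1)<\infty$. There are constants $c_{k,i}$ such that $u_k-c_{k,i}\to0$ in measure on $P_i$.

\step{Step 3: blow-up at an interface}
By Lemma~\ref{lem:two}, no $P_i$ fills $B_{1/4}$. So $\mu_{P_i}(B_{1/4})>0$ for some $i$. Since $D\one_{P_i}=-\sum_{j\ne i}D\one_{P_j}$, there are $j\ne i$ and $q\in B_{1/4}$ at which both $P_i$ and $P_j$ blow up to half-spaces. These half-spaces are complementary.

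By lower semicontinuity and~\eqref{eq:part}, every neighbourhood of $q$ meets $S_{u_k}$ for large $k$. By~\eqref{eq:dense}, there are $q_k\in\Sigma_k$ with $q_k\to q$. Let $\rho_k\to0$ so slowly that $d(q_k,q)=o(\rho_k)$ and that, up to a rotation, the functions $(u_k)_{q,\rho_k}$ satisfy the assumption of Lemma~\ref{lem:two}. Then $\e(u_k,q_k,\rho_k/4)\le2^{Q-1}\e(u_k,q,\rho_k/2)\to0$. By Proposition~\ref{prop:eps}, $q_k\notin\Sigma_k$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Proposition~\ref{prop:eps} gives everything except the dimension bound. Let $\Sigma'\subset\Sigma$ be compact. For small $r$, let $V(r)=\sigma(S_u\cap\{\dist(\cdot,\Sigma')<r\})$, and take a maximal family of $N(r)$ disjoint balls of radius $r$ centered on $\Sigma'$. By~\eqref{eq:upper} and Proposition~\ref{prop:dens}, $V(r)$ is comparable to $N(r)r^{Q-1}$.

By Proposition~\ref{prop:por}, each of these balls contains a ball of radius $cr/2$, centered on $K$, at distance at least $cr/2$ from $\Sigma'$. Hence $V(r)-V(cr/2)\ge c'V(r)$, with $c'=c'(n,\beta)>0$. Iterating, we get $V(r)\le Cr^\delta$ and $N(r)\le Cr^{\delta+1-Q}$. Thus $\dim\Sigma'\le Q-1-\delta$.
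\end{proof}

\begin{remark}\label{rem:per}
Let $E$ be a local perimeter minimizer, and let $v$ be a competitor for $\one_E$ in a ball $B$. By the coarea formula,
\[
\mu_E(B)\le\int_0^1\mu_{\{v>\xi\}}(B)\,d\xi\le\sigma(S_v\cap B)+\int_B|\nabla v|\le\F(v;B)+\tfrac14|B|.
\]
So Theorem~\ref{th:main} applies to $\one_E$ with $\beta=1$.
\end{remark}

\section{Higher regularity}

In this section we prove Theorem~\ref{th:B}. Near a regular point the problem is non-parametric, and we approximate its solution by polynomials of arbitrarily high degree.

\subsection{Polynomial solutions}

We consider pairs $(v,h)$, where $h\colon D_1\to(-\frac12,\frac12)$ is a graph function, $v\in\SB(C_1)$ is bounded, and $S_v$ lies in the graph of $h$. Given two functions $U^\pm$, we write $U_h$ for the function equal to $U^+$ above the graph and to $U^-$ below it. Let $G^\pm(p,v)$ be polynomials of degree at most $2$ in $v$, with coefficients in $C^\infty(\overline C_1)$. A pair is \emph{minimizing} if
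\[
\mathcal J(v,h)=\int_{C_1}\big(|\nabla v|^2+G_h(p,v)\big)+\int_{D_1}\sqrt{1+|\nabla^hh|^2}
\]
is finite and cannot be decreased by compactly supported changes.

Fix $\ell\ge2$, and let $\|G\|$ be the sum of the $C^{\ell+1}$ norms of the coefficients of $G^\pm$. Degrees of polynomials are counted giving weight $2$ to $t$. Let $m=(P,U^+,U^-)$ be a triple of polynomials of degree at most $\ell$, with $P$ defined on $\W$ and $U^\pm$ on $\He^n$. Let $|m|$ be the largest modulus of their coefficients. We set
\[
\E(v,h;m)=\int_{C_1}\big(|v-U_h|^2+|\nabla(v-U_h)|^2\big)+\int_{D_1}\big(|h-P|^2+|\nabla^hh-\nabla^PP|^2\big).
\]

Let $A=\nabla^PP/\sqrt{1+|\nabla^PP|^2}$, with first component $A_1$, and let $W^\pm=|\nabla U^\pm|^2+G^\pm(\cdot,U^\pm)$. The \emph{residual} $R(m)$ of the Euler--Lagrange system has the components
\begin{gather*}
R_1^\pm=2\Delta U^\pm-\de_vG^\pm(\cdot,U^\pm),\qquad R_2^\pm=\langle\nabla U^\pm,(1,-\nabla^PP)\rangle,\\
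R_3=\nabla_0\cdot A-4P\,\de_tA_1+W^+-W^-.
\end{gather*}
Here $R_1^\pm$ are functions on $C_1$, while $R_2^\pm$ and $R_3$ are functions on $D_1$, evaluated at $(P(w),w)$. Let $\widehat R(m)$ collect the Taylor polynomials at $0$ of $R_1^\pm$, $R_2^\pm$, $R_3$, of degrees $\ell-2$, $\ell-1$, $\ell-2$ respectively. We call $m$ \emph{admissible} if $\widehat R(m)=0$.

Minimality and admissibility are preserved by the rescaling, for $r\le1$,
\[
v^r=r^{-1/2}v\circ\delta_r,\qquad h^r=r^{-1}h\circ\delta_r,\qquad G^r(p,v)=rG(\delta_rp,r^{1/2}v),
\]
where $U^\pm$ is rescaled like $v$ and $P$ like $h$. The three residuals are composed with $\delta_r$ and multiplied by $r^{3/2}$, $r^{1/2}$, $r$ respectively. We may also subtract constants $c^\pm$ from $U^\pm$ and from $v$ on the two sides, replacing $G^\pm$ with $G^\pm(p,\cdot+c^\pm)$. This changes neither $\mathcal J$, $\E$ nor $R$.

The linear part of $R$ is
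\[
R^0(m)=\big(2\Delta U^\pm,\ \de_sU^\pm(0,\cdot),\ \Delta_0P\big).
\]
It maps onto the polynomials of the degrees listed above. Indeed, $\Delta=\de_s^2+\nabla_s\cdot\nabla_s$, so one can solve recursively for the coefficients of $U^\pm$ in powers of $s$. In the same way one solves for $P$ in powers of $y_1$.

For small $|m|+\|G\|$, the difference $R-R^0$ has $C^\ell$ norm at most $C(|m|^2+\|G\|)$, and its Lipschitz constant in $m$ is at most $C(|m|+\|G\|)$. This has two consequences.
\begin{itemize}
\item[(a)] By the contraction principle, there is an admissible $m'$ with $|m'-m|\le C|\widehat R(m)|$.
\item[(b)] If $m$ is admissible, then $R(m)$ is a Taylor remainder of $(R-R^0)(m)$. So the residual after rescaling by $r$ is bounded by $C(|m|^2+\|G\|)r^\ell$.
\end{itemize}

\subsection{Improvement of the approximation}

\begin{lemma}\label{lem:high}
There are $\tau,\kappa\in(0,\frac12)$ and $C$, depending on $n$ and $\ell$, for which the following holds. Let $(u,h)$ be minimizing, let $m$ be admissible, and let $\eps>0$. Assume that
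\[
\|h\|_\infty+\|\nabla^hh\|_\infty+\|G\|+|m|+\eps\le\kappa,\qquad\E(u,h;m)\le\eps^2,\qquad\|R(m)\|_\infty\le\kappa\eps.
\]
Then there is an admissible $m'$ with $|m'-m|\le C\eps$ and $\E(u^\tau,h^\tau;(m')^\tau)\le\tau^{2\ell-\frac12}\eps^2$.
\end{lemma}

\begin{proof}
Consider a sequence satisfying the assumptions with $\kappa=1/k$. It suffices to prove the conclusion along a subsequence, with $\tau$ and $C$ independent of the sequence. We omit the index $k$, except in $f_k=(u-U_h)/\eps$ and $\phi_k=(h-P)/\eps$.

\step{Step 1: compactness}
Integrating along $s$ on each side of the graph, we get $\int_{D_1}\sup_s|f_k|^2\,dw\le C$. So the $L^2$ mass of $f_k$ does not concentrate on $\W$. Along a subsequence, $f_k\to f$ in $L^2_{loc}(C_1)$ and $\nabla f_k\rightharpoonup\nabla f$ in $L^2$, where $\nabla f$ is computed on each side of $\W$. Next,
\[
\eps^{-1}(\nabla^hh-\nabla^PP)=\nabla_0\phi_k-2\,\de_t\big((h+P)\phi_k\big)\,e
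\]
is bounded in $L^2$. By the commutator argument after~\eqref{eq:gk}, the mollification of $\phi_k$ in $t$ at scale $\xi$ is within $C\xi^{1/2}$ of $\phi_k$ in $L^2_{loc}$. Its Euclidean gradient is bounded by $C/\xi$ in $L^2_{loc}$. Thus a Euclidean translation of length $\xi^{3/2}$ changes $\phi_k$ by at most $C\xi^{1/2}$ in $L^2_{loc}$.

By the fractional Sobolev embedding, a subsequence of $\phi_k$ converges to some $\phi$ in $L^{2+2a}_{loc}(D_1)$, where $a=a(n)\in(0,\frac12)$. Since $h+P\to0$ uniformly, $\eps^{-1}(\nabla^hh-\nabla^PP)\rightharpoonup\nabla_0\phi$ in $L^2$.

\step{Step 2: expansion of the energy}
Let
\[
\mathcal Q(v,h)=\int_{C_1}|\nabla(v-U_h)|^2+\frac12\int_{D_1}|\nabla^hh-\nabla^PP|^2.
\]
Let $(v,\tilde h)$ agree with $(u,h)$ outside fixed compact sets, and assume $\E(v,\tilde h;m)\le C\eps^2$. We claim that
\begin{equation}\label{eq:Q}
\mathcal Q(u,h)\le\mathcal Q(v,\tilde h)+o(\eps^2).
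\end{equation}

We expand $\mathcal J$ around $m$ for both pairs. The Hessian of $\sqrt{1+|\xi|^2}$ is at most the identity, and tends to it as $\xi\to0$. The quadratic terms of $G$ contribute $o(\eps^2)$. So it is enough to show that the terms of order zero and one differ by $o(\eps^2)$ for the two pairs.

The terms involving only the graphs differ by
\begin{align*}
&\int_{D_1}\langle A,\nabla^{\tilde h}\tilde h-\nabla^hh\rangle+\int_{C_1}(W_{\tilde h}-W_h)\\
&\qquad=-\int_{D_1}(\tilde h-h)\big(\nabla_0\cdot A-2(h+\tilde h)\de_tA_1\big)-\int_{D_1}\int_h^{\tilde h}(W^+-W^-)\,ds\,dw\\
&\qquad=-\int_{D_1}(\tilde h-h)\big(R_3+o(1)(|h-P|+|\tilde h-P|)\big)=o(\eps^2).
\end{align*}

The remaining term for $(v,\tilde h)$ is the integral of $2\langle\nabla U,\nabla(v-U)\rangle+\de_vG(\cdot,U)(v-U)$ over the two sides. Insert a fixed cut-off $\eta$, equal to $1$ near the set where the pairs differ, and integrate by parts using~\eqref{eq:jump} and~\eqref{eq:graph}. The terms with $1-\eta$ and with $\nabla\eta$ are the same for both pairs. On each side we are left with
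\[
-\int\eta\,R_1^\pm(v-U^\pm)\mp2\int_{D_1}\eta\,(v^\pm-U^\pm)\,\langle\nabla U^\pm,(1,-\nabla^{\tilde h}\tilde h)\rangle\,dw,
\]
where the second integrand is evaluated on the graph of $\tilde h$. The first integral is $o(\eps^2)$. In the second, the scalar product equals
\[
R_2^\pm+o(1)\big(|\tilde h-P|+|\nabla^{\tilde h}\tilde h-\nabla^PP|\big),
\]
so it is $o(\eps)$ in $L^2$. The traces $v^\pm-U^\pm$ are $O(\eps)$ in $L^2(dw)$, by~\eqref{eq:jump} applied to $(v-U^\pm)^2$ on one side in the direction $\de_s$. Thus the second integral is $o(\eps^2)$. The same estimates hold for $(u,h)$, and~\eqref{eq:Q} follows.

\step{Step 3: strong convergence}
Fix $\rho<\rho'<\rho''<1$, smooth functions $\psi$ on $\W$ and $\psi^\pm$ on $\He^n$, and the barrier $b$ of~\eqref{eq:barrier} for the radii $\rho,\rho'$. Let $b_k=\min\{b,1+\sup_{D_1}|\phi_k-\psi|\}$. Take $\eta\in C_c^\infty(C_{\rho''};[0,1])$ with $\eta=1$ near $\overline C_{\rho'}$. We define
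\[
\tilde h=P+\eps\max\big\{\psi-b_k,\min\{\phi_k,\psi+b_k\}\big\},\qquad v=(1-\eta)u+\eta\,(U^\pm+\eps\psi^\pm)_{\tilde h}.
\]
Then $\tilde h=h$ outside $D_{\rho'}$, and $\tilde h=P+\eps\psi$ on $D_\rho$. Everywhere $\tilde h$ lies between these two functions, so $\tilde h\to0$ uniformly.

Where $\tilde h\ne h$, we have $b\le|\phi_k-\psi|$ and $\tilde h=P+\eps y$ with $y=\psi\pm b$. There,
\[
\eps^{-1}(\nabla^{\tilde h}\tilde h-\nabla^PP)=\nabla_0y-4(\tilde h\,\de_ty+y\,\de_tP)\,e.
\]
By~\eqref{eq:barrier} and Step~1, the last term tends to $0$ in $L^2$ on this set. Hence the upper limit of $\frac12\eps^{-2}\int|\nabla^{\tilde h}\tilde h-\nabla^PP|^2$ over $D_\rho\cup\{\tilde h\ne h\}$ is bounded by the right-hand side of~\eqref{eq:Gamma}.

For large $k$, we have $v-U_{\tilde h}=\eps\big((1-\eta)f_k+\eta\,(\psi^\pm)_{\tilde h}\big)$, and its gradient is estimated by convexity exactly as in~\eqref{eq:convex}. In particular, $\E(v,\tilde h;m)\le C\eps^2$, so~\eqref{eq:Q} applies.

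Let $\zeta_0\in C_c^\infty(D_\rho)$ and $\zeta^\pm\in C_c^\infty(C_\rho)$, with $\zeta=\zeta^\pm$ on the two sides of $\W$. We let $\psi\to\phi+\zeta_0$ and $\psi^\pm\to f+\zeta^\pm$ as before, and then $\rho',\rho''\to\rho$. We obtain
\begin{align*}
\limsup\Big(\int_{C_\rho}|\nabla f_k|^2&+\frac1{2\eps^2}\int_{D_\rho}|\nabla^hh-\nabla^PP|^2\Big)\\
&\le\int_{C_\rho}|\nabla(f+\zeta)|^2+\frac12\int_{D_\rho}|\nabla_0(\phi+\zeta_0)|^2.
\end{align*}
Therefore the weak convergences of Step~1 are strong in $L^2_{loc}$. Moreover, $\Delta_0\phi=0$, and $f$ solves the Neumann problem on each side of $\W$.

\step{Step 4: the new triple}
Let $\bar m$ consist of the Taylor polynomials of degree $\ell$ at $0$ of $\phi$ and of the two sides of $f$. By Lemma~\ref{lem:neu} and the interior estimates, $|\bar m|\le C(n,\ell)$. Since the linear operators are homogeneous, $R^0(\bar m)=0$. Hence $\widehat R(m+\eps\bar m)=o(\eps)$, and (a) provides an admissible $m'=m+\eps\bar m+o(\eps)$. By strong convergence and Taylor's formula, for small $\tau$,
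\[
\limsup\eps^{-2}\,\E(u^\tau,h^\tau;(m')^\tau)\le C(n,\ell)\,\tau^{2\ell}.
\]
It remains to choose $\tau$ with $C(n,\ell)\tau^{1/2}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Let $p_0\in K\setminus\Sigma$. After a rotation, the normal at $p_0$ is $e_1$. Fix $\ell$, and let $\eps>0$ be small depending on $n$ and $\ell$.

Let $p\in K$ be close to $p_0$. We translate $p$ to $0$ and rescale by a small factor independent of $p$. By Proposition~\ref{prop:eps}, $K\cap C_1$ becomes the graph of a function $h$ with
\[
\|h^r\|_\infty+\|\nabla^{h^r}h^r\|_\infty\le\eps^2\qquad\text{for all }r\le1.
\]
On each side, we subtract from $u$ its mean over a fixed ball away from the graph. Since $\sigma(K\setminus S_u)=0$, the pair $(u,h)$ is minimizing, with $G^\pm$ coming from the last term in~\eqref{eq:MS}. The gradient of $u$ is small by~\eqref{eq:power}. Its $L^2$ norm is then small too, by the Poincar\'e inequality away from the graph and integration along $s$. Thus, if the scaling factor is small, $\|G\|\le\eps^2$ and $\E(u,h;0)\le C\eps^4$. By (a), there is an admissible $m_0$ with $|m_0|\le C\eps^2$.

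Let $\eps_j=\eps\,\tau^{j(\ell-1/4)}$. We construct by induction admissible triples $m_j=(P_j,U_j^+,U_j^-)$ such that, for $r=\tau^j$,
\begin{equation}\label{eq:ind}
\E(u^r,h^r;m_j^r)\le\eps_j^2,\qquad|m_j-m_{j-1}|\le C\eps\,\tau^{(j-1)/4}\quad(j\ge1).
\end{equation}
Suppose that $m_0,\dots,m_j$ are given. Then $|m_j|\le C\eps$. By (b), the residual at scale $r$ is at most $C\eps^2r^\ell\le\kappa\eps_j$.

We subtract the constants $U_j^\pm(0)$ and rescale by $r$. Rescaling does not increase $\|G\|$ or the coefficients of positive degree. The constant term of $P_j^r$ is at most $C\eps$, by~\eqref{eq:ind} and the bound on $h^r$. So Lemma~\ref{lem:high} applies with $\eps_j$. Scaling back multiplies the coefficients of the increment by at most $r^{1/2-\ell}$. This gives~\eqref{eq:ind} for $j+1$.

Consequently, for every $r\le1$ there is an admissible triple with bounded coefficients such that
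\begin{equation}\label{eq:final}
\|h-P\|_{L^2(D_r)}+\|u-U_h\|_{L^2(C_r)}\le Cr^\ell,
\end{equation}
uniformly in $p$. Left translations act on $s$ by translations and on $w$ by affine maps, and $D_r$ contains a Euclidean ball of radius $cr^2$.

Let $l$ be an integer with $\ell\ge2l+2n+3$. We replace $P$ with its Euclidean Taylor polynomial of degree $l$. By~\eqref{eq:final}, on every small Euclidean ball of radius $\rho$, the graph function of $K$ near $p_0$ is within $C\rho^{l+1}$ of a polynomial of degree $l$ in quadratic mean. By Campanato's theorem~\cite{Cam}, it is of class $C^l$. Since $l$ and $p_0$ are arbitrary, $K\setminus\Sigma$ is smooth. It has no characteristic points, because $X_1$ is transversal to the graph.

Finally, let $q\notin K$ be close to $p_0$, let $\rho=\dist(q,K)$, and take as $p$ a nearest point of $K$. Use~\eqref{eq:final} with $r$ comparable to $\rho$ and $B_\rho(q)\subset C_r$. In $B_\rho(q)$ we have
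\[
(2\Delta-\de_v^2G^\pm)(u-U^\pm)=-R_1^\pm,
\]
and all derivatives of $R_1^\pm\circ\delta_r$ are $O(r^{\ell-1})$. By the rescaled interior estimates, the Euclidean derivatives of $u-U^\pm$ at $q$ of order at most $l$ are bounded by $C\rho^{\ell-Q/2-2l}\le C$. Thus all derivatives of $u$ are locally bounded on either side of $K\setminus\Sigma$, and $u$ is smooth up to it.
\end{proof}

\end{document}
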